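# Positive isotropic curvature and macroscopic dimension one up to homotopy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov conjectured that a manifold with positive isotropic curvature looks like a graph above its curvature scale. Chow and Wang recently disproved this for Urysohn width. We prove that it holds up to homotopy, wherever Ricci flow with surgery is available, and that the scale depends only on the scalar curvature. If scal ≥ n(n−1), the Kuratowski embedding deforms to a graph within any neighbourhood of radius greater than rₙ, where rₙ < 2.25 and rₙ → π/4. For these manifolds this gives Gromov's sharp filling radius conjecture up to a factor tending to 1. We also prove a sharp Llarull-type theorem, with rigidity, for all homotopy classes of maps into arbitrary closed targets of sectional curvature at most 1.

## 1. Introduction

A Riemannian manifold of dimension $n\ge4$ has *positive isotropic curvature* (PIC) if
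$$R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}>0$$
for every orthonormal four-frame. Ricci flow with surgery shows that such manifolds are assembled from spherical pieces along a graph. In dimension four this is due to Hamilton, Chen–Zhu and Chen–Tang–Zhu [Ha, CZ, CTZ]. Huang [Hu1] extended it to general four-orbifolds and to open four-manifolds of bounded geometry. In higher dimensions, in the absence of incompressible space forms, it is due to Brendle [Br] for $n\ge12$ and, after [Ch, Cho], to Brendle–Tsiamis [BT] for all $n\ge5$.

These theorems are topological. Gromov [G2, §3(b)] proposed a metric version: isotropic curvature at least $\sigma>0$ should bound the Urysohn 1-width of the universal cover by $C(n)\sigma^{-1/2}$. Chow and Wang [CW] showed that this fails on $S^n$ for every $n\ge4$. We prove the bound for a weaker invariant introduced in [G1], the radius of contractibility to a 1-complex.

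### Results

Call a continuous map $X\to Y$ **graphical** if it is homotopic to a composition $X\to G\to Y$, where $G$ is a finite graph. A graphical map vanishes on homology and homotopy groups of degree at least two. If $X$ is a connected manifold with finite fundamental group, graphical means null-homotopic.

Call a closed connected manifold $(M^n,g)$ **admissible** in each of these cases:

1. $n=3$, $M$ is orientable, and $\operatorname{scal}>0$.
2. $n=4$ and $g$ has PIC.
3. $n\ge5$, $g$ has PIC, and $M$ contains no nontrivial incompressible $(n-1)$-dimensional spherical space form.

The topological condition in case 3 is that of [Br, BT]. It is automatic if $\pi_1M$ is torsion-free. We use it only to quote the existence of the flow. Our proofs allow isolated orbifold singularities, so the condition can be dropped wherever the orbifold flow of [Hu2] is available.

Let $\iota:M\to L^\infty(M)$, $\iota(x)=d(x,\cdot)$, be the Kuratowski embedding. Let $U_r(M)$ be the open $r$-neighbourhood of its image. Put
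$$r_n=\sqrt{\frac{\pi^2}{16}+\frac1{2(n-1)}}+\sqrt{\frac{\log(8n+8)}{n-1}}.$$
Then $r_n<2.25$ for all $n\ge3$, and $r_n\to\pi/4$.

**Theorem A.** *Let $(M^n,g)$ be admissible with $\operatorname{scal}\ge n(n-1)$. Then $\iota:M\to U_r(M)$ is graphical for every $r>r_n$. In particular, every homology or homotopy class of degree at least two dies in $U_r(M)$, and*
$$\operatorname{FillRad}(M,g)\le r_n.$$

Here $\operatorname{FillRad}$ is the infimum of the $r$ for which the fundamental class dies in $U_r(M)$. The unit sphere has filling radius $\frac12\arccos(-\frac1{n+1})>\pi/4$ [Kat]. Thus the constant is asymptotically optimal.

For maps into manifolds we obtain the exact constant. Write $\|df\|$ for the pointwise operator norm.

**Theorem B.** *Let $(M^n,g)$ be admissible. Let $N$ be a closed Riemannian manifold of dimension at least two with sectional curvature at most $1$. Let $f:M\to N$ be smooth, and put $m=\min(n,\dim N)$.*

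1. *If $\operatorname{scal}>n(m-1)\|df\|^2$ everywhere, then $f$ is graphical.*
2. *Suppose that $\operatorname{scal}\ge n(n-1)\|df\|^2$ everywhere and $f$ is not graphical. Then, after a constant rescaling, $g$ has constant curvature $1$ and $f$ is a totally geodesic isometric immersion.*

For example, suppose $g\ge g'$ are metrics on $M$, with $g$ admissible, $\operatorname{scal}_g\ge n(n-1)$ and $\sec_{g'}\le1$. Applying part 2 to the identity shows that $g=g'$ and that this metric has constant curvature $1$.

The proof of Theorem A also gives a result that needs no surgery.

**Corollary C.** *If a closed connected manifold of dimension $n\ge3$ has $\operatorname{Ric}\ge n-1$, then $\iota:M\to U_r(M)$ is null-homotopic for every $r>r_n$.*

### Comparison with earlier work

*Metric consequences of PIC.* Earlier quantitative results include a systole bound for stable minimal tori [FS], bandwidth and focal radius bounds under additional hypotheses [ChZ], and an eigenvalue bound on two-forms [CW]. I know of no earlier bound for the contractibility radius when $n\ge4$. For $n=3$, Theorem A with a different constant follows from the width estimates of [GL, LM].

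*Filling radius.* Gromov conjectured that $\operatorname{scal}\ge n(n-1)$ implies $\operatorname{FillRad}(M)\le\operatorname{FillRad}(S^n)$; see [Gu, Conjecture 1A]. Wilhelm [W] proved this inequality when $\sec\ge1$. Katz's bound $\operatorname{FillRad}\le\frac13\operatorname{diam}$ gives $\pi/3$ when $\operatorname{Ric}\ge n-1$, and Corollary C improves this for large $n$. For spin manifolds, [WXYZ] gives bounds that depend on additional large-scale data. Theorem A proves the conjectured inequality for admissible manifolds up to a factor $1+O(\sqrt{\log n/n})$. We do not obtain the exact constant in a fixed dimension.

*Llarull-type theorems.* The theorems of Llarull, Goette–Semmelmann and Listing [Ll, GS, Li] require a nonzero degree or index, and a target with nonnegative curvature operator. Theorem B needs only an upper curvature bound on the target. It also detects torsion homotopy classes. Lee–Wan [LW] treat general homotopy classes under Ricci-type positivity assumptions on the domain.

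For $n\ge4$, scalar curvature alone does not force a map to be graphical. The product of a large round $S^{n-2}$ and a tiny round $S^2$ violates the conclusions of both theorems, although it has nonnegative isotropic curvature.

### Method

We carry a map along the Ricci flow with surgery by a heat equation. The parts of the manifold that disappear are thin, so the map is graphical on them. The number of surgeries is not bounded as the surgery scale tends to zero. We therefore need estimates that cross each surgery with no loss.

The smooth estimate for Theorem A is an exponential form of Bamler's variance inequality [Ba]. The smooth estimate for Theorem B uses the coupling of Ricci flow and harmonic map heat flow in Lee–Tam [LT] and Lee–Wan [LW]. The new steps are the two lossless surgery arguments and Proposition 4, which turns concentration of measure into a homotopy.

## 2. Ricci flow with surgery

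A *strong $\varepsilon$-neck of radius $h$ at time $t$* is a region parametrized by $\Sigma\times(-\varepsilon^{-1},\varepsilon^{-1})$, with $\Sigma=S^{n-1}/\Gamma$ a spherical space form, that has two properties. First, the flow is defined on it during $[t-h^2/n^2,t]$, and no earlier surgery in this interval touches it. Second, $h^{-2}g(t+h^2\tau)$ is $\varepsilon$-close in $C^{\lfloor1/\varepsilon\rfloor}$ to the shrinking cylinder
$$ds^2+(1-2(n-2)\tau)g_\Sigma,\qquad -n^{-2}\le\tau\le0.$$

We use the existence theory in the following form.

**Theorem S.** *Let $(M,g)$ be admissible and $0<\varepsilon<1/100$. There are times*
$$0=t_0<\dots<t_J\le \frac{n}{2\min\operatorname{scal}_g}$$
*and closed, possibly disconnected, orbifolds $M_0=M,M_1,\dots,M_J=\emptyset$ with at most isolated singularities. Each $M_j\times[t_j,t_{j+1})$ carries a Ricci flow of positive scalar curvature, and $g(0)=g$.*

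*Each $M_j$ is the union of a compact retained part $K_j$ and a compact discarded part $D_j$. They meet along their common boundary, whose finitely many components we call cuts. The following hold.*

* **(S1)** *Near $K_j$ the flow extends smoothly to time $t_{j+1}$. The orbifold $M_{j+1}$ is obtained from $K_j$ by attaching a cap $B^n/\Gamma$ along each cut. Its initial metric agrees with the limit metric on $K_j$.*
* **(S2)** *Each cut is the section $\{s=0\}$ of a strong $\varepsilon$-neck at time $t_{j+1}$, of radius $h\le\varepsilon^2$. The half-necks $\{s\le0\}$ lie in $K_j$ and are pairwise disjoint.*
* **(S3)** *For $t<t_{j+1}$ close to $t_{j+1}$, there is a continuous map of $D_j$ onto a finite graph that is constant on each cut and whose fibres have diameter less than $\varepsilon$ in $(M_j,g(t))$.*

For $n=3$ this is Perelman's construction [P, KL]. For $n=4$ see [CTZ] and [Hu1, §§4–5]. For $n\ge5$ it is the construction of [Br], with the pinching estimate of [BT].

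Here is how the statement is read off from those constructions. The canonical neighbourhood scale $r$ and the surgery parameter $\delta$ can be taken arbitrarily small, which gives (S2). Just before a surgery, every discarded point has a canonical neighbourhood of diameter at most $Cr$, with $C$ independent of $r$. So a component of $D_j$ either has diameter at most $Cr$ or is a chain of necks. Such a chain closes up cyclically, or ends in caps and cuts; see [MT, Appendix] and [Hu1, Propositions 2.3–2.4]. Collapsing the cross-sections and the cores of the caps maps the component to a point, an interval or a circle. This is (S3).

Some accounts also discard positively curved components of any size. We instead let such a component flow smoothly until it shrinks to a point. The bound on $t_J$ holds because $(\partial_t-\Delta)\operatorname{scal}\ge\frac2n\operatorname{scal}^2$ and surgery does not decrease $\min\operatorname{scal}$.

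### A descent lemma

In the next two lemmas, $Y$ is a relatively open subset of a convex set in a Euclidean space.

**Lemma 1.** *Let $X$ be compact, let $p:X\to G$ be a continuous surjection onto a finite graph, and let $u:X\to Y$ be continuous. If the convex hull of $u(p^{-1}(y))$ lies in $Y$ for each $y\in G$, then $u$ is graphical.*

*Proof.* By compactness and openness, we can subdivide $G$ so that the convex hull of $u(p^{-1}(e))$ lies in $Y$ for each closed edge $e$. For each vertex $v$ choose $w(v)\in u(p^{-1}(v))$, and extend $w$ linearly over the edges. The straight-line homotopy from $u$ to $w\circ p$ stays in $Y$. ∎

**Lemma 2.** *Suppose that, for $t<t_{j+1}$ close to $t_{j+1}$, we have maps $\hat u_t:M_j\to Y$ such that:*

1. *$\hat u_t$ is constant on each cut;*
2. *$\hat u_t|_{K_j}$ converges uniformly to a map $K_j\to Y$ as $t\to t_{j+1}$;*
3. *the convex hull of the image under $\hat u_t$ of each fibre in (S3) lies in $Y$.*

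*Extend the limit by constants over the caps to a map $u_+:M_{j+1}\to Y$. If $u_+$ is graphical, then so is $\hat u_t$ for $t$ close to $t_{j+1}$.*

*Proof.* Collapse each cut to a point, and denote the quotients by $\bar M$, $\bar K$ and $\bar D$. The map $\hat u_t$ descends to $\bar M$.

The caps are cones, so collapsing them is a homotopy equivalence $M_{j+1}\to\bar K$. Hence the limit map is graphical on $\bar K$. For $t$ close to $t_{j+1}$, a straight-line homotopy shows that $\hat u_t|_{\bar K}$ is graphical too. Lemma 1 shows that $\hat u_t|_{\bar D}$ is graphical.

The complexes $\bar K$ and $\bar D$ meet in finitely many points. Thus $\bar M$ is homotopy equivalent to $\bar K\sqcup\bar D$ with one edge attached for each cut. Extend the two homotopies over these edges. The resulting map factors through the two graphs joined by the same edges. ∎

In both applications we modify a map near each cut using a smooth function $\chi:M_j\to[0,1]$ that equals $1$ near the cut. We specify $\chi$ only on the retained half-neck. On the discarded side it drops to zero in a thin collar inside $\{0\le s\le1\}$. We choose these collars so that the supports for different cuts are disjoint.

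## 3. From concentration to contraction

Let $M^n$ be a closed connected Riemannian manifold, and fix $\Lambda>2\varepsilon>0$. Cover $M$ by balls $B(z_\alpha,\varepsilon)$, $1\le\alpha\le Q$. A smooth partition of unity subordinate to this cover is a map
$$u_0:M\to P=\Big\{u\in\mathbb R^Q:u_\alpha\ge0,\ \sum u_\alpha=1\Big\}.$$
Let $A_{\alpha\beta}=1$ if $d(z_\alpha,z_\beta)\ge\Lambda$, and $A_{\alpha\beta}=0$ otherwise. Then $\langle Au,u\rangle$ is the probability that two independent samples from $u$ are at distance at least $\Lambda$. Set
$$\eta=\frac1{8n+8},\qquad Y=\{u\in P:\langle Au,u\rangle<\eta\}.$$
Since $\langle Au_0,u_0\rangle=0$, the map $u_0$ takes values in $Y$.

We need a known fact about clique complexes [Me, Kah], whose proof we recall. A vertex counts as its own neighbour.

**Lemma 3.** *Let $k\ge-1$. If every set of at most $2k+2$ vertices of a nonempty finite graph has a common neighbour, then its clique complex is $k$-connected.*

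*Proof.* We use the following nerve theorem [Bj, Theorem 10.6]. Suppose a complex is covered by subcomplexes whose nonempty $i$-fold intersections are $(k-i+1)$-connected. Then it is $k$-connected if and only if the nerve is.

The case $k=-1$ is trivial. For $k\ge0$, cover the clique complex by the closed stars of its vertices, which are contractible. For $2\le i\le k+2$, an intersection of $i$ stars is the clique complex of the common neighbours of their centres. This graph is nonempty, and any $2k+2-i$ of its vertices have a common neighbour in it. Since $2k+2-i\ge2(k-i+1)+2$, the intersection is $(k-i+1)$-connected by induction. The nerve contains the full $(k+1)$-skeleton of the simplex on its vertices, so it is $k$-connected. ∎

**Proposition 4.** *If $u_0:M\to Y$ is graphical, then so is $\iota:M\to U_{\Lambda/2}(M)$. The same holds with "null-homotopic" in place of "graphical".*

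*Proof.* Suppose $u_0$ factors up to homotopy through $p:M\to G$. We may take $p$ simplicial. Let $W$ be its simplicial mapping cylinder. This is a finite complex of dimension at most $n+1$ that contains $M$ and deformation retracts to $G$. The map $u_0$ extends to $u:W\to Y$. It suffices to extend $\iota$ to a map $W\to U_{\Lambda/2}(M)$. In the null-homotopic case, take $G$ to be a point.

Let $\eta'=\max_W\langle Au,u\rangle<\eta$. Choose
$$2\eta'<\theta_0<\theta_1<\dots<\theta_{n+1}=\frac1{4n+4}.$$
Subdivide $W$ so that, on each simplex, every function $(Au)_\alpha$ oscillates by less than $\theta_0$ and less than every gap $\theta_{i+1}-\theta_i$. For a simplex $\sigma$ with barycentre $b_\sigma$, define
$$I_\sigma=\{\alpha:(Au(b_\sigma))_\alpha<\theta_{\dim\sigma}\},\qquad C_\sigma=\bigcup_{\alpha\in I_\sigma}B(\iota(z_\alpha),\Lambda/2).$$
The balls are open balls in $L^\infty(M)$, so $C_\sigma\subset U_{\Lambda/2}(M)$. These sets have three properties.

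*(a) If $\tau$ is a face of $\sigma$, then $C_\tau\subset C_\sigma$.* This follows from the oscillation bound.

*(b) If $\sigma\subset M$, then $\iota(\sigma)\subset C_\sigma$.* Given $x\in\sigma$, choose $\alpha$ with $u_\alpha(x)>0$. Then $(Au(x))_\alpha=0$, so $\alpha\in I_\sigma$. Also $d(x,z_\alpha)<\varepsilon<\Lambda/2$.

*(c) Each $C_\sigma$ is $n$-connected.* Finitely many open balls of radius $\Lambda/2$ in $L^\infty$ have a common point exactly when their centres have pairwise distances less than $\Lambda$. Indeed, the average of the pointwise maximum and minimum of the centres is then a common point. By the nerve theorem for open convex covers, $C_\sigma$ is homotopy equivalent to the clique complex on $I_\sigma$ in which $\alpha,\beta$ are neighbours when $A_{\alpha\beta}=0$.

Regard $u(b_\sigma)$ as a probability measure on the indices. By Markov's inequality, the complement of $I_\sigma$ has measure at most $\eta'/\theta_0<1/2$. The non-neighbours of any $\alpha\in I_\sigma$ have measure less than $1/(4n+4)$. So $I_\sigma$ is nonempty, and any $2n+2$ of its elements have a common neighbour in $I_\sigma$. Lemma 3 gives (c).

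Now extend $\iota$ over the simplices outside $M$, in order of increasing dimension, so that each $\sigma$ maps into $C_\sigma$. By (a) and (b), the boundary of $\sigma$ already maps into $C_\sigma$. By (c) and $\dim\sigma\le n+1$, the extension exists. ∎

## 4. Proof of Theorem A

Fix $0<\varepsilon<1/100$, and take a flow as in Theorem S. It is extinct by time $T=1/(2(n-1))$. Use the construction of Section 3 for the initial metric, with
$$\Lambda=2r_n+6\varepsilon.$$
Since $\varepsilon$ is arbitrary, Proposition 4 reduces the theorem to showing that $u_0:M\to Y$ is graphical.

### 4.1. A barrier

Put
$$c=\frac{(n-1)\pi^2}{4},\qquad k=1+\frac c2,\qquad z=\sqrt{2\log(1/\eta)},\qquad \omega=\sqrt k+z.$$
Then $r_n=\omega\sqrt T$. Define $a>0$ by $1-8aT=k/\omega^2$, and write $a_t=a/(1-8at)$.

Choose a smooth function $\psi$ on $[0,\infty)$ with $\psi=0$ on $[0,3\varepsilon]$, with $0\le\psi''\le2$, and with $\psi''=2$ on $[4\varepsilon,\infty)$. Integration gives
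$$0\le\psi'(d)\le2d,\qquad (\psi')^2\le4\psi,\qquad \psi(d)\ge(d-4\varepsilon)_+^2.$$
For $0\le t\le T$ set
$$\Psi(d,t)=(1-8at)^{-k/2}\exp\big(a_t\psi(d)-4ar_n^2\big).$$
This function is nondecreasing in both variables, and it is independent of $d$ for $d\le3\varepsilon$. Moreover,
$$\frac{\Psi_t}{\Psi}=4ka_t+8a_t^2\psi,\qquad \frac{\Psi_d}{\Psi}\le2a_td,\qquad \frac{\Psi_{dd}}{\Psi}\le2a_t+4a_t^2\psi.$$
Since $4k=2c+4$, we obtain
$$\Psi_t-\frac cd\Psi_d-2\Psi_{dd}\ge0.\tag{1}$$
Finally, $4ar_n^2=(\omega^2-k)/2=z\sqrt k+z^2/2$. Therefore
$$\log\Psi(0,T)=k\log\Big(1+\frac z{\sqrt k}\Big)-z\sqrt k-\frac{z^2}2<-\frac{z^2}2=\log\eta.\tag{2}$$

Between surgeries, evolve $u$ by $\partial_tu=\Delta_{g(t)}u$. This keeps $u$ in $P$. By interior estimates, $u$ extends smoothly to time $t_{j+1}$ near $K_j$.

We will continue $u$ across the surgeries so that
$$V(x,y,t):=\langle Au_t(x),u_t(y)\rangle\le\Psi(d_t(x,y),t)\tag{3}$$
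whenever $x$ and $y$ lie in the same component.

Inequality (3) holds at $t=0$. Indeed, if $V(x,y,0)>0$, then $d_0(x,y)\ge\Lambda-2\varepsilon=2r_n+4\varepsilon$, and so $\Psi\ge1\ge V$.

### 4.2. Smooth time intervals

**Lemma 5.** *On a closed orbifold with isolated singularities and metrics satisfying $\partial_tg\ge-2\operatorname{Ric}$, the heat equation preserves (3).*

*Proof.* Write $\mathcal L=\partial_t-\Delta_x-\Delta_y$, so that $\mathcal LV=0$. By the maximum principle, it suffices to find at each point a smooth upper support function for $\Psi(d_t(x,y),t)$ on which $\mathcal L$ is nonnegative at that point. Near the diagonal we use $\Psi(0,t)$.

Away from the diagonal we use Bamler's choice of variation fields [Ba]. Let $\gamma:[0,d]\to M_j$ be a unit-speed minimizing geodesic from $x$ to $y$ at time $t$. Identify the tangent spaces along $\gamma$ by parallel transport. For small vectors $v$ at $x$ and $w$ at $y$, set
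$$Z(s)=\cos\frac{\pi s}{2d}\,v^\perp+\sin\frac{\pi s}{2d}\,w^\perp+\Big(1-\frac sd\Big)v^\top+\frac sd\,w^\top.$$
Let $L(\exp_xv,\exp_yw,t')$ be the $g(t')$-length of the curve $s\mapsto\exp_{\gamma(s)}Z(s)$. All exponential maps are taken at time $t$. The interior of $\gamma$ contains no singular point. At a singular endpoint we make the construction in a uniformizing chart.

The function $L$ is a smooth upper support function for the distance. At $(x,y,t)$, the first and second variation formulas give
$$|\nabla_xL|^2+|\nabla_yL|^2=2,\qquad \partial_tL\ge-\int_\gamma\operatorname{Ric}(\gamma',\gamma'),$$
and, because $\cos^2+\sin^2=1$,
$$(\Delta_x+\Delta_y)L=\frac{(n-1)\pi^2}{4d}-\int_\gamma\operatorname{Ric}(\gamma',\gamma').$$
Thus $\mathcal LL\ge-c/d$. By (1), $\Psi(L,t)$ is the required support function. ∎

By (2), (3) and bilinearity, we have the following consequence:
$$\operatorname{diam}_{g(t)}S\le3\varepsilon\quad\Longrightarrow\quad\operatorname{conv}u_t(S)\subset Y.\tag{4}$$

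### 4.3. Crossing a surgery

In each retained half-neck choose a point $p\in\{s=-20\}$. Take $\chi=0$ for $s\le-11$ and $\chi=1$ for $-10\le s\le0$. Near this cut, put
$$\hat u_t(x)=(1-\chi(x))u_t(x)+\chi(x)u_t(p).$$
Elsewhere put $\hat u_t=u_t$. Take the limit on $K_j$ as $t\to t_{j+1}$, and extend it by constants over the caps. This defines the smooth initial map $u_+$ on $M_{j+1}$.

**Lemma 6.** *The map $u_+$ satisfies (3).*

*Proof.* Let $d_+$ be the distance in $M_{j+1}$, and let $d_K$ be the intrinsic distance in $K_j$, both at time $t_{j+1}$. Passing to the limit in (3) gives
$$V(x',y',t_{j+1})\le\Psi(d_K(x',y'),t_{j+1})$$
for the unmodified map and for $x',y'$ in the same component of $K_j$.

Each value $u_+(x)$ is a convex combination of values of $u$ at one or two points, which we call the *sources* of $x$. They are $x$ itself if $\chi(x)<1$, and $p$ if $\chi(x)>0$. Here $\chi=1$ on the caps. By bilinearity, it suffices to prove
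$$d_K(x',y')\le\max\{d_+(x,y),3\varepsilon\}\tag{5}$$
whenever $x'$ is a source of $x$ and $y'$ is a source of $y$.

For each cut, let $E$ be the union of its cap and $\{-20\le s\le0\}$. Cross-sections have intrinsic diameter at most $4h$. A path along which $s$ changes by $b$ has length at least $0.9bh$. Let $\gamma$ be a minimizing path from $x$ to $y$ in $M_{j+1}$.

If $\gamma$ lies in a single $E$, then $x'$ and $y'$ lie in $\{-20\le s\le-10\}$. Hence $d_K(x',y')\le20h<3\varepsilon$.

Suppose instead that $\gamma$ lies in no single $E$. If $x'\ne x$, then $x'=p$, and $x$ lies in the cap or in $\{s>-11\}$. The path $\gamma$ then has length at least $8h$ before it first reaches $\{s=-20\}$. Replace this initial segment by a path from $p$ within that cross-section, of length at most $4h$. If $y'\ne y$, treat the final segment in the same way. These two segments do not overlap.

We now have a path from $x'$ to $y'$ of length at most $d_+(x,y)$. Each visit to a cap lies in a subpath of length at least $18h$ that starts and ends on $\{s=-10\}$. Replace that subpath by a path in this cross-section. The result lies in $K_j$ and is no longer than $\gamma$. This proves (5). ∎

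### 4.4. Conclusion

Lemmas 5 and 6 give (3), and hence (4), throughout the flow.

For $t$ close to $t_{j+1}$, each point in the support of $\chi$ is within distance $30h<\varepsilon$ of the corresponding $p$. By (4), $\hat u_t$ is homotopic to $u_t$ in $Y$.

A fibre in (S3), together with the sources of its points, has diameter at most $3\varepsilon$. So (4) also gives the third hypothesis of Lemma 2. The first two hold by construction.

Since $M_J$ is empty, backward induction using Lemma 2 shows that $u_0$ is graphical. This proves Theorem A. ∎

*Proof of Corollary C.* The metrics $g(t)=(1-2(n-1)t)g$ satisfy $\partial_tg\ge-2\operatorname{Ric}$ on $[0,T)$, so Lemma 5 applies. For $t$ close to $T$ their diameter is less than $3\varepsilon$. By (4), $u_t$ is then null-homotopic in $Y$, and hence so is $u_0$. Apply Proposition 4. ∎

## 5. Proof of Theorem B

### 5.1. The smooth estimate

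Write $R=\operatorname{scal}$ and $\Box=\partial_t-\Delta$. Along a Ricci flow, evolve $f$ by the harmonic map heat flow
$$\partial_tf=\operatorname{tr}_{g(t)}\nabla df.$$
On a closed orbifold, a solution exists for a short time. It continues as long as the metric is smooth and $\|df\|$ is bounded.

At a given point, let $\lambda_1\ge\dots\ge\lambda_n$ be the singular values of $df$, with orthonormal singular vectors $e_i$. Extend $e_1$ by radial parallel transport in space, and by $\partial_te_1=\operatorname{Ric}(e_1)$ in time. It remains a unit vector, so $|df(e_1)|^2$ is a lower support function for $\|df\|^2$. The Ricci terms in the Bochner formula cancel, as in [LT]. At the given point,
$$\Box|df(e_1)|^2=-2|\nabla df(\cdot,e_1)|^2+2\lambda_1^2\sum_{i\ge2}K_i\lambda_i^2.\tag{6}$$
Here $K_i\le1$ is the sectional curvature of the plane spanned by $df(e_1)$ and $df(e_i)$. We set $K_i=0$ if this plane is degenerate. Since $df$ has rank at most $m$,
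$$\Box\|df\|^2\le2(m-1)\|df\|^4$$
in the barrier sense.

Assume the hypothesis of part 1, and put $b=n(m-1)$. By compactness, there is $\lambda>0$ such that initially
$$\|df\|^2\le\varphi(R),\qquad\text{where}\quad\varphi(R)=\frac R{b+\lambda^{-2}R}<\lambda^2.\tag{7}$$
The function $\varphi$ is increasing and concave. Hence
$$\Box\varphi(R)\ge\frac2nR^2\varphi'(R)=2(m-1)\varphi(R)^2.$$
By the maximum principle, (7) is preserved between surgeries. We next show how to preserve it across a surgery.

### 5.2. Making the map constant on a neck

For nearby points $q,y\in N$ and $0\le c\le1$, write
$$\Phi_c(y)=\exp_q\big((1-c)\exp_q^{-1}y\big).$$

**Lemma 7.** *Given $n$, $N$ and $\lambda$, there are constants $\kappa\in(0,1)$ and $\ell>3$, and a smooth nondecreasing function $\chi:\mathbb R\to[0,1]$, with the following properties. We have $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[\ell-1,\infty)$.*

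*Let $\varepsilon$ be sufficiently small. On a strong $\varepsilon$-neck of radius $h\le\varepsilon^2$ at time $t$, put $\sigma=s+\ell$. Suppose $f$ solves the harmonic map heat flow with $\|df\|\le\lambda$ on*
$$\{|\sigma|\le\ell\}\times(t-h^2/n^2,t].$$
*Choose $p\in\{\sigma=0\}$ and set $q=f_t(p)$. Then $\hat f=\Phi_{\chi(\sigma)}(f_t)$ satisfies*
$$\|d\hat f\|\le\max\{\|df_t\|,(1-\kappa/2)\lambda\}$$
*at every point of $\{0\le\sigma\le\ell\}$.*

*Proof.* Rescale the domain parabolically so that $h=1$ and the final time is $0$. Multiply distances in $N$ by $(\lambda h)^{-1}$, where $h$ is the original radius. Then $\|df\|\le1$. Let $X(x)$ be the gradient of $\frac12d(q,\cdot)^2$ at $f(x,0)$.

*Step 1: a dichotomy.* We claim that there is $\kappa\in(0,1)$ with the following property. Suppose $\varepsilon\le\kappa$, $\ell\ge\kappa^{-1}$ and $2\ell\varepsilon<1$. Then at time $0$, every unit vector $v$ based in $\{1\le\sigma\le2\}$ satisfies
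$$|df(v)|\le1-\kappa\qquad\text{or}\qquad d\sigma(v)\,\langle df(v),X\rangle\ge\tfrac12.\tag{8}$$

If not, take a sequence of counterexamples with $\kappa\to0$, and lift them to $S^{n-1}\times[-\ell,\ell]$. Fix an isometric embedding of $N$ in a Euclidean space. Rescale it as above, and translate $q$ to the origin.

The second fundamental forms of the rescaled targets tend to zero. Thus $\Box f\to0$ uniformly, with $f$ regarded as a vector-valued function. The gradient bound controls the spatial oscillation of $f$. Integrating the equation against a fixed cutoff function controls its oscillation in time. So the maps are locally uniformly bounded.

By interior parabolic $W^{2,p}$ estimates, a subsequence converges locally uniformly, together with its spatial derivatives, up to time $0$. The limit $F$ solves the heat equation on the shrinking cylinder $S^{n-1}\times\mathbb R$. It satisfies $\|dF\|\le1$ and $F(p,0)=0$. Also $X\to F(\cdot,0)$.

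In the limit we obtain a unit vector $v$, based at a point with $1\le\sigma\le2$, such that
$$|dF(v)|=1,\qquad d\sigma(v)\langle dF(v),F\rangle\le\tfrac12.$$
Let $e$ be the fixed vector $dF(v)$, and put $w=\langle F,e\rangle$. Then $|\nabla w|\le1$, and $\nabla w=v$ at the base point of $v$. Along a Ricci flow,
$$\Box|\nabla w|^2=-2|\nabla^2w|^2.$$
By the strong maximum principle, $\nabla w$ is a parallel unit vector field. Since $n-1\ge2$, it equals $\pm\partial_\sigma$. At time $0$ we therefore have $w=\pm\sigma$ and $v=\pm\partial_\sigma$, with the same sign. It follows that $d\sigma(v)\langle dF(v),F\rangle=\sigma\ge1$. This contradiction proves (8).

*Step 2: the cutoff.* Choose $\chi$ nondecreasing, zero on $(-\infty,1]$ and positive on $(1,\infty)$, with
$$\chi'\le\frac\kappa{3200}\ \text{ on }[1,2],\qquad \chi'\le\frac{\chi}{80\sigma}\ \text{ on }[2,\infty).$$
Because $\int^\infty d\sigma/\sigma$ diverges, we can arrange that $\chi=1$ for large $\sigma$. Fix $\ell>\max(3,\kappa^{-1})$ such that $\chi=1$ on $[\ell-1,\infty)$. Then take $\varepsilon$ small.

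*Step 3: the estimate.* In the original metric of $N$, the image of $\{0\le\sigma\le\ell\}$ lies in an arbitrarily small ball about $q$. Let $J(r)$, $0\le r\le1$, be a nonzero Jacobi field along a radial geodesic in that ball, with $J(0)=0$. Hessian comparison gives $(\log|J|)'\ge1/(2r)$. Hence
$$\|d\Phi_c\|\le\sqrt{1-c}\le1-c/2.$$
Also $|\partial_c\Phi_c|=|X|$, and the Gauss lemma gives
$$\langle d\Phi_c(\xi),\partial_c\Phi_c\rangle=-(1-c)\langle\xi,X\rangle.$$

For $\sigma\ge1$ we have $|d\sigma|\le2$ and $|X(x)|\le d(p,x)\le2(\sigma+4)\le10\sigma$. Therefore every unit vector $v$ satisfies
$$|d\hat f(v)|\le(1-\chi/2)|df(v)|+20\sigma\chi'\tag{9}$$
and
$$|d\hat f(v)|^2\le|df(v)|^2-2(1-\chi)\chi'\,d\sigma(v)\langle df(v),X\rangle+400\sigma^2(\chi')^2.\tag{10}$$

Where $\sigma\le1$, the map is unchanged.

Where $1\le\sigma\le2$, we have $\chi\le1/2$ and can use (8). In the first alternative, (9) gives $|d\hat f(v)|\le1-\kappa+40\chi'\le1-\kappa/2$. In the second, (10) gives
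$$|d\hat f(v)|^2\le|df(v)|^2-\tfrac12\chi'+1600(\chi')^2\le|df(v)|^2.$$

Where $\sigma\ge2$, (9) gives
$$|d\hat f(v)|\le(1-\chi/2)|df(v)|+\chi/4\le\max\{|df(v)|,\tfrac12\}.$$
Undoing the rescaling proves the lemma. ∎

### 5.3. Proof of part 1

Fix $\kappa,\ell,\chi$ from Lemma 7. Then take a flow as in Theorem S with $\varepsilon$ sufficiently small. We construct $f$ inductively so that (7) always holds.

Suppose this has been done up to time $t_j$. By Section 5.1, $f$ exists on $M_j\times[t_j,t_{j+1})$ and satisfies (7). By interior estimates, it extends smoothly to $t_{j+1}$ near $K_j$.

For $t$ near $t_{j+1}$, define $\hat f_t=\Phi_\chi(f_t)$ near each cut, with $q=f_t(p)$, and $\hat f_t=f_t$ elsewhere. On $K_j$ this changes the map only in the regions $\{-\ell\le s\le0\}$. Extend $\hat f_{t_{j+1}}|_{K_j}$ by constants over the caps. This gives a smooth map $f_+:M_{j+1}\to N$.

To apply Lemma 7, we must check that no earlier modification of the map affects its space-time domain. Suppose the map was changed at a point $x\in\{-2\ell\le s\le0\}$ at a surgery time $t'\in(t_{j+1}-h^2/n^2,t_{j+1})$. At time $t'$, the point $x$ lies in a neck of that surgery, of some radius $h'$, within distance $2\ell h'$ of its cut.

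Comparing the scalar curvature at $(x,t')$ in the two necks gives $h'\le2h$. The earlier cut is therefore within distance $4\ell h$ of $x$. If $\varepsilon\ll1/\ell$, it meets the present strong neck. This contradicts the fact that the neck is untouched by that surgery.

So Lemma 7 applies. On the neck, $R\ge h^{-2}\ge\varepsilon^{-4}$. For small $\varepsilon$ this implies $\varphi(R)\ge(1-\kappa/2)^2\lambda^2$. Thus $f_+$ satisfies (7) on $K_j$. It satisfies (7) on the caps because it is constant there. This completes the construction.

Embed $N$ in a Euclidean space, and let $Y$ be a fixed open tubular neighbourhood of $N$. Scaling $\chi$ to zero gives a homotopy from $\hat f_t$ to $f_t$. Since $\|df_t\|\le\lambda$, the image under $\hat f_t$ of a fibre in (S3) has diameter $O(\lambda\varepsilon+\lambda\ell\varepsilon^2)$. For small $\varepsilon$, its convex hull lies in $Y$.

Lemma 2 and backward induction show that the initial map is graphical in $Y$. Composing with the retraction $Y\to N$ proves part 1. ∎

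### 5.4. Proof of part 2

Run the Ricci flow and the harmonic map heat flow for a short time. The metrics remain admissible, since Ricci flow preserves both PIC and positive scalar curvature. Put
$$\rho=\frac R{n(n-1)},\qquad\mu=\rho-\|df\|^2.$$
By (6) and $\Box R=2|\operatorname{Ric}|^2$, the upper support function $\rho-|df(e_1)|^2$ for $\mu$ satisfies, at its point of contact,
$$\Box\big(\rho-|df(e_1)|^2\big)=2(n-1)(\rho+\lambda_1^2)\mu+\mathcal E,\tag{11}$$
where
$$\mathcal E=\frac{2\,|\operatorname{Ric}-\frac Rng|^2}{n(n-1)}+2|\nabla df(\cdot,e_1)|^2+2\lambda_1^2\sum_{i\ge2}(\lambda_1^2-K_i\lambda_i^2).$$
Every term of $\mathcal E$ is nonnegative. Hence $\mu\ge0$ is preserved, and $\mu$ is a supersolution of the heat equation.

If $\mu$ is not identically zero, then it is everywhere positive at some positive time. Part 1 then shows that $f$ is graphical, contrary to the hypothesis.

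So $\mu\equiv0$. At positive times the support function has a local minimum at its point of contact, and (11) forces $\mathcal E=0$. Thus $g(t)$ is Einstein, and $\rho$ is constant in space. Since $\lambda_1^2=\rho>0$, we also get $\lambda_i^2=\rho$ and $K_i=1$ for all $i\ge2$.

Every unit vector can now serve as $e_1$. Hence $\nabla df=0$, and $N$ has curvature $1$ on every plane tangent to the image. Therefore $f_t:(M,\rho g(t))\to N$ is a totally geodesic isometric immersion. By the Gauss equation, $\rho g(t)$ has constant curvature $1$. Letting $t\to0$ completes the proof. ∎
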